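# The density of states of the Anderson–Bernoulli model is log-Hölder continuous of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Anderson model on $\mathbb Z^d$, $d\ge2$, with any bounded, non-constant i.i.d. potential. We prove that the density of states of an interval of length $\varepsilon$ is at most $C\exp(-c(\log\log 1/\varepsilon)^2)$, at all energies and all disorder strengths. This improves the 1983 bound $C/\log(1/\varepsilon)$ of Craig and Simon to every power of the logarithm, in particular for Bernoulli potentials.

## 1. Introduction

Let $H=\Delta+V$ on $\ell^2(\mathbb Z^d)$, where $\Delta\psi(x)=\sum_{y\sim x}\psi(y)$. The $V_x$ are i.i.d. with a compactly supported law $\mu$ that is not a point mass. The density of states is the measure $\mathcal N(I)=\mathbb E\langle\delta_0,\mathbf 1_I(H)\delta_0\rangle$. It is *log-Hölder of order $p$* if $\mathcal N([E-\varepsilon,E+\varepsilon])\le C(\log 1/\varepsilon)^{-p}$.

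### Previous results

* Craig and Simon [CS] proved order $p=1$ for all bounded ergodic potentials. Bordenave [B] recently extended logarithmic regularity to other graphs.
* Wegner estimates [W, CHK] transfer the continuity of $\mu$ to $\mathcal N$. They give no modulus of continuity when $\mu$ has atoms.
* For $d=1$, $\mathcal N$ is Hölder continuous for every $\mu$ [LP, CKM].
* For continuum models, Germinet and Klein [GK] obtained orders $p<3d/8$ near the bottom of the spectrum.
* On the lattice, weak Wegner estimates for Bernoulli potentials are known within multiscale analysis. They hold near the spectral edge (Ding–Smart [DS], Li–Zhang [LZ], and Li–Liu–Zhang [LLZ] in all dimensions), and for $d=2$ at large disorder away from finitely many energies (Li [L]).
* Imbrie [I] obtained any prescribed order $p$ when $\mu$ is uniform on $N$ equally spaced values, with $N$ large depending on $p$ and the disorder large depending on $N$. He identifies $p>d$ as the natural threshold for localization and leaves the Bernoulli case $N=2$ open.

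To my knowledge, $p=1$ has remained the best order valid throughout the spectrum of the Bernoulli model, for every $d\ge2$ and every disorder strength.

### New results

**Theorem 1.** Let $d\ge2$. There are $C,c>0$, depending only on $d$ and $\mu$, such that for all $E\in\mathbb R$ and $0<\varepsilon\le1/3$,
$$\mathcal N([E-\varepsilon,E+\varepsilon])\le C\exp\big(-c(\log\log 1/\varepsilon)^2\big).$$
In particular, $\mathcal N$ is log-Hölder of every order.

This follows from a bound on quasimodes. Put $\Lambda_L=\{1,\dots,L\}^d$.

**Theorem 2.** Let $d\ge2$, $E\in\mathbb R$, $L\ge1$ and $k\ge2$. The probability that some real $\psi\neq0$ supported in $\Lambda_L$ satisfies
$$\|(H-E)\psi\|_{\ell^\infty(\mathbb Z^d)}\le e^{-k}\|\psi\|_\infty$$
is at most $CL^{d+1}e^{-c(\log k)^2}$, with $C,c>0$ depending only on $d$ and $\mu$.

Localization is neither assumed nor proved. I also do not prove Hölder continuity, which remains open for $d\ge2$.

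### The idea

Our comparison of replicas echoes the strategy by which Gorodetski, Kleptsyn and Monakov [GKM] prove regularity of stationary measures. That strategy has two parts.

1. If averaging does not destroy concentration, convexity forces independent replicas to align. This produces an object with a deterministic image, which non-degeneracy forbids.
2. The resulting gain is uniform in the initial condition, and one step distorts scales only boundedly. The gain can therefore be repeated over many scales.

Their theorems do not apply here, because the transfer matrices have unbounded dimension. Both parts have loose analogues in our proof.

For the first part, suppose that a cube often resonates with a fixed boundary condition. By convexity, three neighbouring replicas of the potential then often resonate together. This produces a solution that vanishes at many sites, and so does not feel the randomness there (Section 5). Section 4 forbids such solutions.

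For the second part, Section 3 proves bounded distortion for the local amplitude of a resonant solution. Section 6 then collects a gain $k^{-c}$ at each of $c\log k$ amplitude scales.

Several ideas are borrowed. The cone property is used as in [CS, LZ]. Propagation along diagonals, the choice of a sparse Cauchy surface, and the encoding of solutions by short lists of constraints appear in [DS, LLZ]. Lemma 3 is the elliptical potential lemma of online regression, and Lemma 4 is a stable form of Odlyzko's argument [O]. The use of replicas is related to decoupling [CTV], and the conditioning in Section 6 is related to [CGK].

## 2. Preliminaries

### Two-valued potentials

We use the Bernoulli decomposition of [AGKW]. Let $g$ be the quantile function of $\mu$. There is $p\in(0,1)$ with
$$\inf_{0<t<1}\big[g(1-p+pt)-g((1-p)t)\big]>0.$$
Indeed, if $\operatorname{supp}\mu$ has a gap, let $1-p$ be the mass to its left. Otherwise $g$ is continuous on $[0,1]$, and we take $1-p=\mu((-\infty,v])$ for an interior point $v$ that is not an atom.

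Let $t$ be uniform on $(0,1)$. Choosing $g(1-p+pt)$ with probability $p$, and $g((1-p)t)$ otherwise, gives the law $\mu$. We do this at every site and condition on all the variables $t_x$.

Theorem 2 is trivial for large $|E|$. Absorbing a bounded $E$ into $V$, it therefore suffices to prove it for $E=0$ under the following assumption, for some $\beta>0$.

> The $V_x$ are independent. Each takes two values in $[-1/\beta,1/\beta]$ that differ by at least $\beta$, and each value has probability at least $\beta$.

From now on, constants depend only on $d$ and $\beta$. The parameters $a,\ell,k,N$ are assumed sufficiently large, and all functions are real. We write
$$B_r=\{x\in\mathbb Z^d:|x|_1\le r\},\qquad Q_r=\{x\in\mathbb Z^d:|x|_\infty\le r\}.$$
For a set $Q$, let $Q^+$ be $Q$ together with its neighbours. Distances to subspaces are Euclidean.

### Boundary conditions and states

For finite $Q$, put $[f,g]_Q=\sum_{x\in Q}(f\Delta g-g\Delta f)(x)$.

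An *$\varepsilon$-boundary condition* on $Q$ is a non-random convex set $\mathcal K=-\mathcal K$ of functions $Q^+\to[-1,1]$ such that $|[f,g]_Q|\le\varepsilon$ for all $f,g\in\mathcal K$.

A *state with sources $X$* is a function $\psi\in\mathcal K$ with $|H\psi|\le\varepsilon$ on $Q\setminus X$. We always require $X\subset Q$ and $|X|\le2$. A state is *source-free* if $X=\emptyset$.

Let $\psi,\psi'$ be states with sources $X$ for $H=\Delta+V$ and $H'=\Delta+V'$ respectively. Expanding $[\psi,\psi']_Q$ gives the two-replica identity
$$\Big|\sum_{Q}(V-V')\psi\psi'+\sum_{X}(\psi H'\psi'-\psi'H\psi)\Big|\le3|Q|\varepsilon.\tag{1}$$

### Chains

Let $e\in\{\pm e_1,\dots,\pm e_d\}$ and suppose $|H\psi(w+e)|\le\eta$. Then some site $w'\ne w$, equal or adjacent to $w+e$, satisfies
$$|\psi(w')|\ge\frac{|\psi(w)|-\eta}{2d+1/\beta}.$$
Iterating gives a *chain from $w$ in direction $e$*. Each step increases the $e$-coordinate by 1 or 2, and after $n$ steps $|\psi|\ge C^{-n}|\psi(w)|-\eta$.

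The chain uses the equation only in the cone $w+\{z:z\cdot e>|z|_1/2\}$. These $2d$ cones are disjoint.

### Two linear lemmas

**Lemma 3.** Let $u_1,\dots,u_m\in\mathbb R^n$ have norm at most $R$, and let $t>0$. Put
$$P_i=I+t^{-2}\sum_{j\le i}u_ju_j^{T},\qquad \|u\|_i=(u^TP_i^{-1}u)^{1/2}.$$

(a) If $|u_j\cdot\xi|\le t$ for all $j\le i$, then $|u\cdot\xi|\le(|\xi|^2+i)^{1/2}\|u\|_i$ for all $u$.

(b) For $g>1$, at most $n\log(1+mR^2t^{-2})/(2\log g)$ indices $i$ satisfy $\|u_i\|_{i-1}\ge gt$.

*Proof.* Part (a) is Cauchy–Schwarz, since $\xi^TP_i\xi\le|\xi|^2+i$. For (b), use $\det P_i=(1+t^{-2}\|u_i\|_{i-1}^2)\det P_{i-1}$ and $\det P_m\le(1+mR^2t^{-2})^n$. ∎

**Lemma 4.** Let $S$ be a set of $N$ sites, and let $\Phi,Y\subset\mathbb R^S$ be non-random subspaces. Let $0<\tau\le e^{-N}$ and $m\ge8\dim\Phi/\beta$. With probability at least $1-e^{-\beta m/8}$, no $\phi\in\Phi$ satisfies
$$\|\phi\|_\infty\le2,\qquad \#\{x:|\phi(x)|\ge\tau\}\ge\dim Y+m,\qquad \operatorname{dist}(V\phi,Y)\le\tau^3.$$

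*Proof.* Choose a maximal-order minor of largest absolute value in a basis matrix of $Y$. By Cramer's rule, this gives $I\subset S$ with $|I|=\dim Y$ and coefficients $|b_{xy}|\le1$ such that $z_x=\sum_{y\in I}b_{xy}z_y$ for all $z\in Y$.

Condition on $V|_I$. For $x\notin I$, define a linear form on $\Phi$ by
$$u_x(\phi)=V_x\phi(x)-\sum_{y\in I}b_{xy}V_y\phi(y).$$
It has norm at most $CN$. Any $\phi$ as in the statement satisfies $|u_x(\phi)|\le t:=(N+1)\tau^3$.

Reveal the $V_x$, $x\notin I$, one at a time. When $x$ is reached, let $\|\cdot\|$ be the norm of Lemma 3 built from the earlier forms. Call $x$ *exposed* if the form $\phi\mapsto\phi(x)$ has norm at least $\tau/(3\sqrt N)$. This is decided before $V_x$ is revealed. If $\phi$ exists, Lemma 3(a) shows that at least $m$ sites are exposed.

At an exposed site, the two possible forms $u_x$ differ in norm by at least $\beta\tau/(3\sqrt N)$. Hence, with conditional probability at least $\beta$,
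$$\|u_x\|\ge\beta\tau/(6\sqrt N)\ge t/\tau.$$
By Lemma 3(b), this happens at most $4\dim\Phi\le\beta m/2$ times. Comparison with a binomial variable and Chernoff's bound finish the proof. ∎

## 3. Bounded distortion

A lattice solution can vanish on a ball without vanishing just outside it. We show that, with high probability, no state for a fixed boundary condition does so, even approximately. Put $C_1=2\cdot40^{5d}$.

**Lemma 5.** Let $\mathcal K$ be an $\varepsilon$-boundary condition on $Q$, and fix $X$ with $B_{2a}\subset Q\setminus X$. Fix an integer $R\in[a,a+a^{1/10}]$ and numbers $0<h\le1$ and $0<\tau\le\exp(-a^{d+1})$ with $|Q|\varepsilon\le h^2\tau^{C_1}$. With probability at least $1-e^{-\sqrt a}$, no state with sources $X$ satisfies
$$\max_{B_a}|\psi|\le\tau^{C_1}h,\qquad \max_{B_R}|\psi|\ge\tau h,\qquad \max_{B_{R+5d}}|\psi|\le h.$$

*Proof.* Divide all such states by $h$. Then $|H\psi|\le\tau^{C_1}$ on $B_{2a}$, and the error in (1) is at most $3\tau^{C_1}$.

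**Step 1: a sparse base.** Take $y\in B_R$ with $|\psi(y)|\ge\tau$. Since $y\notin B_a$, we may assume $y_1\ge a/d$, at the cost of a factor $2d$ in probability. For $0\le j\le5d$, put
$$\tau_j=\tau^{2\cdot40^j},\qquad s_j=\frac{a}{2^{j+1}d},\qquad A_j=\{x\in B_{R+j}:x_1>s_j,\ |\psi(x)|\ge\tau_j\}.$$
The chain from $y$ in direction $-e_1$ stays in $B_R$ while $x_1\ge2$, so $|A_0|\ge ca$. The sets $A_j$ increase and have at most $(5a)^d$ elements. Hence $|A_{j+1}|\le a^{1/4}|A_j|$ for some $j<5d$.

Choose an integer $s$ with $s_{j+1}<s-1<s\le s_j$ such that
$$U=A_{j+1}\cap\{x_1\in\{s-1,s\}\}$$
has size $n\le Ca^{-3/4}|A_j|$. Since $A_j$ misses $B_a$, some sphere $\{|x|_1=r\}$ with $r\le R+j$ contains at least $|A_j|/(2a^{1/10})$ points of $A_j$.

Write $\sigma=\tau_j$, so that $\tau_{j+1}=\sigma^{40}$. Every factor $e^{Ca\log a}$ below is smaller than $1/\sigma$.

Let $\Gamma=\{x\in B_{r+1}:x_1\ge s-1\}$. For $\xi\in\mathbb R^U$, define $\phi_\xi$ on $\Gamma$ as follows. On the two base layers, it is $\xi$ extended by zero. For $x_1\ge s+1$, the value $\phi_\xi(x)$ is determined recursively by $H\phi_\xi(x-e_1)=0$, which involves only sites of $\Gamma$. For $\xi=\psi|_U$ we get
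$$|\psi-\phi_\xi|\le e^{Ca}\sigma^{40}\le\sigma^{39}\quad\text{on }\Gamma.\tag{2}$$
Put
$$S=\{x:|x|_1=r,\ x_1\ge s,\ |\phi_\xi(x)|\ge\sigma/2\},\qquad S'=S+e_1,\qquad N=|S|.$$
Our choices give
$$N\ge ca^{9/10},\qquad N\ge n\sqrt a.\tag{3}$$

**Step 2: fixing the data.** There are at most $Ca^2$ choices of $(j,s,r)$, and at most $(Ca^d)^n$ choices of $U$ of size $n$.

By the recursion, $\phi_\xi$ on $\Gamma\cap B_r$ depends only on $\xi$ and $V|_{B_{r-1}}$. Condition on $V|_{B_{r-1}}$. The set $S$ is then determined by the position of $\xi$ relative to $Ca^d$ hyperplanes in $\mathbb R^n$. So $S$ has at most $(Ca^d)^n$ possible values.

By (3), it suffices to bound the probability by $Ce^{-cN}$ for each fixed choice of these data. Indeed,
$$Ca^2\sum_{n\ge0}(Ca^d)^{2n}\exp(-ca^{9/10}-cn\sqrt a)\le e^{-\sqrt a}.$$

Fix the data, and condition on $V$ outside $S\cup S'$. Let $\mathcal F$ be the set of all pairs $(V,\psi)$ that are consistent with this conditioning and give these data. The set $\mathcal F$ is non-random. We must bound the probability that the actual potential occurs in it.

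The map $\xi\mapsto\phi_\xi|_S$ is now non-random. The recursion on the sphere of radius $r+1$ gives
$$\phi_\xi|_{S'}=T(V\phi_\xi|_S)+T'\xi\tag{4}$$
with non-random matrices $T,T'$. We have $T_{w+e_1,w}=-1$. Every other entry $T_{x,w}$ vanishes unless $x_1>w_1+1$, and $|T_{x,w}|\le C^{x_1-w_1}$. The Neumann series for $T^{-1}$ thus has at most $2a$ terms, and $\|T^{-1}\|\le e^{Ca\log a}\le1/\sigma$.

**Step 3: the randomness on $S$.** Let $\theta\in(0,1/6)$ be a small constant. Let $Z\subset\mathbb R^{S'}$ be a fixed subspace with $\dim Z\le(1-\theta)N$.

If $\psi|_{S'}$ is within $\sigma^6$ of $Z$, then (2) and (4) put $V\phi_\xi|_S$ within $2\sigma^5$ of $T^{-1}(Z+\operatorname{ran}T')$. Apply Lemma 4 with threshold $\sigma/2$ and $m=N-\dim Z-n$. This gives
$$\mathbb P\big(\exists\psi:\ (V,\psi)\in\mathcal F,\ \operatorname{dist}(\psi|_{S'},Z)\le\sigma^6\big)\le e^{-\beta(N-\dim Z)/16}.\tag{5}$$
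Sum (5) over the coordinate subspaces of dimension $\lfloor3\theta N\rfloor$, and fix $\theta$ so small that the sum is at most $e^{-cN}$. Outside an event of this probability, every $\psi$ with $(V,\psi)\in\mathcal F$ satisfies
$$\#\{x\in S':|\psi(x)|\ge\sigma^7\}\ge3\theta N.\tag{6}$$

**Step 4: the randomness on $S'$.** Put $p=\lfloor(1-\theta)N\rfloor$. If all vectors $\psi|_{S'}$ from $\mathcal F$ lie within $\sigma^6$ of one subspace of dimension at most $p$, then (5) finishes the proof.

Otherwise, choose $(V^i,\psi^i)\in\mathcal F$, $1\le i\le p$, so that the vectors $\psi^i|_{S'}$ span at least half the supremal $p$-volume. Each is at distance at least $\sigma^6/2$ from the span of the others, since otherwise replacing it would more than double the volume. The $p\times N$ matrix $\Psi$ with these rows therefore has a right inverse of norm at most $\sigma^{-7}$.

Now condition on $V|_S$. For $(V,\psi)\in\mathcal F$, equations (1) and (2) give, for each $i$,
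$$\sum_{S'}\psi^iV\phi_\xi=\sum_{S'}V^i\psi^i\phi_\xi-\sum_S(V-V^i)\psi^i\phi_\xi-\sum_X(\psi H^i\psi^i-\psi^iH\psi)+O(N\sigma^{39}).$$
View the sums on the right as vectors indexed by $i$. The first two are fixed linear functions of $\xi$. The third lies in a fixed space of dimension at most 4. Hence $V\phi_\xi|_{S'}$ lies within $\sigma^{31}$ of a fixed subspace of dimension at most $N-p+n+4\le2\theta N$.

By (4), $\phi_\xi|_{S'}$ ranges over a fixed space of dimension at most $n$. When (6) holds, at least $3\theta N$ of its coordinates have absolute value at least $\sigma^8$. Lemma 4, with threshold $\sigma^8$ and $m=\theta N$, bounds the remaining probability by $e^{-cN}$. ∎

Given $\varepsilon$ and $a$, define the *local amplitude* of $\psi$ by
$$M(z)=\max\Big\{\varepsilon^{1/3},\ \max_{z+B_a}|\psi|\Big\}.$$

**Proposition 6.** Let $\varepsilon=e^{-k}$, with $k\le\exp(a^{1/20})$ and $|Q|\le e^{k/3}$. Let $\mathcal K$ be an $\varepsilon$-boundary condition on $Q$, and fix $z$ and $X$ with $z+B_{2a}\subset Q\setminus X$. With probability at least $1-\exp(-a^{1/3})$, every state with sources $X$ satisfies
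$$M(z')\le\exp(a^{d+2})\,M(z)\qquad\text{for all }z'\sim z.$$

*Proof.* Take $z=0$. Apply Lemma 5 to all admissible triples $(R,h,\tau)$ for which $\log h$ and $\log\tau$ are integers in $[-k,0]$. The total failure probability is at most $a(k+1)^2e^{-\sqrt a}\le\exp(-a^{1/3})$.

Put $g(i)=\log\big(\max_{B_{a+i}}|\psi|/M(0)\big)$. This function is nondecreasing and at most $k/3$. Suppose that $g(1)>a^{d+2}$, and let $c_1=1/(4C_1)$. We claim that
$$g(i+5d)>(1+c_1)g(i)\qquad\text{for }1\le i\le a^{1/10}.$$
If this fails for some $i$, take
$$R=a+i,\qquad \log h=\Big\lceil\log\max_{B_{R+5d}}|\psi|\Big\rceil,\qquad \log\tau=-\lceil2c_1g(i)\rceil.$$
Then $\max_{B_R}|\psi|\ge e^{-c_1g(i)-1}h\ge\tau h$, and $M(0)\le e^{-g(i)}h\le\tau^{C_1}h$. Also $\tau\le\exp(-a^{d+1})$ and $|Q|\varepsilon\le M(0)^2\le h^2\tau^{C_1}$. This contradicts Lemma 5 and proves the claim.

Iterating the claim gives a value of $g$ of at least $\exp(ca^{1/10})>k$, which is impossible. Hence $g(1)\le a^{d+2}$. ∎

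## 4. States are rarely small

In Sections 4 and 5 we fix
$$Q=Q_\ell,\quad Q'=Q_{\ell/2},\quad \varepsilon=e^{-\ell^2},\quad \gamma=\varepsilon^{1/200},\quad a=\lfloor\ell^{1/(32d)}\rfloor,\quad G=\exp(\ell^{31/16}).$$
Call $w\in Q$ *steep* for $\psi$ if $|\psi(w)|\ge\varepsilon^{1/3}$ and some neighbour $y$ satisfies $|\psi(y)|\le G^{-2}|\psi(w)|$.

We use Kleitman's theorem [K]: if $j$ vectors in a Euclidean space have norm greater than $\rho$, then a set of diameter at most $\rho$ contains at most $\binom j{\lfloor j/2\rfloor}$ of their $2^j$ subset sums.

Each $V_x$ can be generated so that, with probability $2\beta$, it is a fair choice between its two values. Conditioning on which sites use a fair choice gives the following consequence. If at least $j$ of the fixed vectors $v_x$ have norm greater than $\rho/\beta$, then
$$\mathbb P\Big(\sum V_xv_x\text{ lies in a given set of diameter at most }\rho\Big)\le Cj^{-1/2}.\tag{7}$$

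**Lemma 7.** With probability at least $1-e^{-\ell}$, the following holds for all $X\subset Q$ with $|X|\le2$. Every $\psi:Q^+\to[-1,1]$ with $|H\psi|\le\varepsilon$ on $Q\setminus X$ has at most $C\ell^{d-1/16}$ steep sites.

*Proof.* If $w$ is steep, with neighbour $y$, there is an integer power $t\in[\varepsilon^{1/2},1/G]$ of $G$ such that $|\psi(w)|\ge Gt$ and $|\psi(y)|\le t$. There are at most $\ell^{1/16}$ such powers.

Fix $t$, $X$ and the direction $y-w$, which by symmetry we take to be $e_1$. Call the corresponding sites $w$ *bad*. It suffices to show that, with probability at least $1-\exp(-c\ell^{d-1/2})$, every $\psi$ has at most $C\ell^{d-1/8}$ bad sites.

**Parametrization.** Let $\xi\in\mathbb R^n$, $n\le C\ell^{d-1}$, list the values of $\psi$ on $Q^+\setminus(Q+e_1)$ and the values of $H\psi$ on $X$. Solving the equation in direction $e_1$ gives vectors $u_x=u_x(V)$ with $|u_x|\le e^{C\ell}$ and
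$$|\psi(x)-u_x\cdot\xi|\le e^{C\ell}\varepsilon\le t.$$
So every bad site satisfies $|u_w\cdot\xi|\ge Gt/2$ and $|u_{w+e_1}\cdot\xi|\le2t$.

Call $x_1-x_2$ the *height* of $x$. The recursion reads
$$u_{w+e_1}+u_{w-e_2}=-V_wu_w-u_{w-e_1}-u_{w+e_2}-\sum_{i\ge3}(u_{w+e_i}+u_{w-e_i}),$$
with a fixed vector added when $w\in X$. The two sites on the left have height one more than $w$. The sites on the right have height at most that of $w$. Thus $u_x$ depends only on potentials at heights below that of $x$.

Cut the lines of direction $e_1+e_2$ in $Q$ into $\nu\asymp\ell^d/b$ segments, each with at most $b=\lceil\ell^{1/4}\rceil$ sites. Order the segments by increasing height, and along each line in the direction $e_1+e_2$. On a segment with consecutive sites $w_1,w_2,\dots$, the recursion gives
$$u_{w_i+e_1}=v_i-\sum_{j\le i}(-1)^{i-j}V_{w_j}u_{w_j}.\tag{8}$$
Here all $v_i$ and $u_{w_j}$ are determined by the potentials on earlier segments.

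**A fixed list of constraints.** Fix $F\subset Q$. For a segment $\Sigma$, let $\|\cdot\|_\Sigma$ be the norm of Lemma 3, with parameter $2t$, built from the vectors $u_{w+e_1}$ with $w\in F$ in earlier segments. Put
$$Z_\Sigma(F)=\#\{w\in\Sigma:\|u_w\|_\Sigma\ge G^{2/3}t,\ \|u_{w+e_1}\|_\Sigma\le2G^{1/3}t\}.$$
The norm and the first condition are determined by earlier segments. By (7) and (8), the $j$-th site that satisfies the first condition satisfies the second with conditional probability at most $Cj^{-1/2}$.

Hence $Z_\Sigma(F)\le b$ has conditional mean at most $C\sqrt b$. By Azuma's inequality,
$$\sum_\Sigma Z_\Sigma(F)\le C\nu\sqrt b\le C\ell^{d-1/8}\tag{9}$$
outside probability $e^{-c\nu/b}\le\exp(-c\ell^{d-1/2})$. After decreasing $c$, a union bound gives (9) simultaneously for all $F$ with $|F|\le\ell^{d-3/4}$.

**Choosing the list.** Given $\psi$, build $F$ by scanning the segments in order. If $\Sigma$ contains a bad site $w$ with $\|u_{w+e_1}\|_\Sigma>2G^{1/3}t$, add one such site to $F$. Lemma 3(b) gives
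$$|F|\le Cn\ell^2/\log G\le\ell^{d-3/4}.$$
By Lemma 3(a), every bad $w\in\Sigma$ has $\|u_w\|_\Sigma\ge cGt\ell^{-d/2}\ge G^{2/3}t$. So, in a segment where nothing was added, $Z_\Sigma(F)$ counts every bad site. The number of bad sites is at most $b|F|+C\ell^{d-1/8}\le C\ell^{d-1/8}$. ∎

Define the *size* of a state to be $\max_{(Q')^+}|\psi|$, and put $\delta=\ell^{-1/32}$.

**Proposition 8.** Let $\mathcal K$ be an $\varepsilon$-boundary condition on $Q$. With probability at least $1-1/\ell$, every state with sources in $Q'$ and size $\rho\ge\gamma^{50}$ satisfies $|\psi(y)|\ge\gamma\rho$ for all but a fraction $C\delta$ of the sites $y\in Q'$.

*Proof.* Given $X\subset Q'$, call $z\in Q_{3\ell/4}$ *far* if $z\notin X+Q_{2a}$. With the stated probability, the conclusion of Lemma 7 holds, and so does that of Proposition 6 for all $X$ and all far $z$.

Take $w\in(Q')^+$ with $|\psi(w)|=\rho$. One of the $2d\ge4$ cones at $w$ avoids $X$. Within $10a$ steps, the chain in that direction reaches a far site where $|\psi|\ge e^{-Ca}\rho$.

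Any two far sites are joined by a path of far sites of length at most $C\ell$. Indeed, each of the two excluded cubes meets at most one coordinate ray from a given far site. So some ray reaches the boundary of $Q_{3\ell/4}$, which is connected and consists of far sites.

Since $a^{d+2}\le\ell^{1/16}$, Proposition 6 gives, for every far $y$,
$$M(y)\ge\exp(-C\ell a^{d+2})\rho\ge\gamma^{1/2}\rho>\varepsilon^{1/3}.$$
If $y+B_a$ contains no steep site, follow a shortest path to $y$ from a site where $M(y)$ is attained. By induction along this path,
$$|\psi|\ge G^{-2a}\gamma^{1/2}\rho\ge\gamma\rho\ge\varepsilon^{1/3}.$$
The sites of $Q'$ that are not far, or that lie within distance $a$ of a steep site, number at most $Ca^d\ell^{d-1/16}\le C\delta\ell^d$. ∎

## 5. Non-concentration for every boundary condition

**Proposition 9.** For every $\varepsilon$-boundary condition on $Q$, the probability that there is a source-free state of size at least $\gamma$ is at most $C\ell^{-1/96}$.

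*Proof.* Let $A$ be the set of potentials that have such a state. Let $A'\supset A$ be the corresponding set for size at least $\gamma^{50}$. For each $V\in A'$, fix a source-free state $\psi_V$ of size at least $\gamma^{50}$, and of size at least $\gamma$ if $V\in A$.

Write $V^x$ for $V$ with its value at $x$ switched. Put $V^{xy}=(V^x)^y$ and $\lambda_x=V^x_x-V_x$. Let $x,x',y$ be independent uniform sites of $Q'$, independent of $V$.

Switching a value changes probabilities by a bounded factor. Jensen's inequality therefore gives
$$\mathbb P(V,V^{xy},V^{x'y}\in A)\ge c\,\mathbb P(V^y,V^x,V^{x'}\in A)=c\,\mathbb E\big[\mathbb P(V^x\in A\mid V)^3\big]\ge c'\,\mathbb P(A)^3.\tag{10}$$
We show that the left side is at most $C\delta$, which proves the proposition.

**Step 1: discarding exceptional events.** On the event in (10), write
$$\psi=\psi_V,\qquad \psi_1=\psi_{V^{xy}},\qquad \psi_2=\psi_{V^{x'y}}.$$
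By Proposition 8 and bounded change of measure, the following hold outside probability $C\delta$:

* The sites $x,x',y$ are distinct.
* At each of these sites, $|\psi|$, $|\psi_1|$ and $|\psi_2|$ are at least $\gamma^2$.
* If $V^y\in A'$, then $|\psi_{V^y}(y)|\ge\gamma^{51}$.

If $V^y\in A'$, then (1) for $\psi$ and $\psi_{V^y}$ gives $\beta\gamma^{53}\le3|Q|\gamma^{200}$, which is false. Hence
$$V^y\notin A'.\tag{11}$$
We will discard one more event of probability $C\delta$, and then contradict (11).

**Step 2: a state that vanishes at $y$.** Put
$$\chi=\tfrac12\big(\psi_2(y)\psi_1-\psi_1(y)\psi_2\big)\in\mathcal K.$$
Then $\chi(y)=0$. Up to an error of at most $\varepsilon$ at each site of $Q$,
$$H\chi=-\tfrac12\lambda_x\psi_2(y)\psi_1(x)\,\mathbf 1_{\{x\}}+\tfrac12\lambda_{x'}\psi_1(y)\psi_2(x')\,\mathbf 1_{\{x'\}}.$$
So $\chi$ is a state for $V$ with sources $\{x,x'\}$, and $|H\chi(x)|\ge\gamma^5$.

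Define a linear form that depends on $(V,x,x')$ but not on $y$:
$$\Theta(f)=\psi(x')\Big(f(x)+\frac{Hf(x)}{\lambda_x}\Big)+\psi(x)\Big(f(x')+\frac{Hf(x')}{\lambda_{x'}}\Big).$$
Write $\approx$ for equality up to $O(|Q|\varepsilon)$. Then
$$\Theta(\psi)\approx2\psi(x)\psi(x'),\qquad 2\Theta(\chi)\approx\psi(x)\psi_1(x')\psi_2(y)-\psi(x')\psi_2(x)\psi_1(y).\tag{12}$$
Applying (1) to the three pairs of replicas gives
$$\begin{aligned}
\lambda_y\psi(y)\psi_1(y)&\approx-\lambda_x\psi(x)\psi_1(x),\\
\lambda_y\psi(y)\psi_2(y)&\approx-\lambda_{x'}\psi(x')\psi_2(x'),\\
\lambda_x\psi_1(x)\psi_2(x)&\approx\lambda_{x'}\psi_1(x')\psi_2(x').
\end{aligned}$$
Consequently,
$$2\lambda_y\psi(y)\Theta(\chi)\approx\psi(x)\psi(x')\big[\lambda_x\psi_1(x)\psi_2(x)-\lambda_{x'}\psi_1(x')\psi_2(x')\big]\approx0,$$
and so $|\Theta(\chi)|\le\gamma^{197}$.

**Step 3: comparison with a state independent of $y$.** For each triple $(V,x,x')$ for which it is possible, fix a state $\chi_0$ with sources $\{x,x'\}$ such that
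$$|H\chi_0(x)|\ge\gamma^5,\qquad |\Theta(\chi_0)|\le\gamma^{197}.$$
By Step 2, this is possible on our event. The state $\chi_0$ has size at least $\gamma^6$ and is chosen independently of $y$. By Proposition 8, outside probability $C\delta$ we have $|\chi_0(y)|\ge\gamma^7$.

Put
$$\zeta=H\chi_0(x)\,\chi-H\chi(x)\,\chi_0\in C\mathcal K.$$
Then $|\zeta(y)|\ge\gamma^{12}$ and $|\Theta(\zeta)|\le C\gamma^{197}$. The source at $x$ cancels, so $|H\zeta|\le C\varepsilon$ on $Q\setminus\{x'\}$. Since $|[\psi,\zeta]_Q|\le C\varepsilon$, we also have $\psi(x')H\zeta(x')\approx0$. Thus $|H\zeta|\le\gamma^{197}$ on all of $Q$.

Finally, put
$$\zeta'=\gamma^4\big(\psi(y)\zeta-\zeta(y)\psi\big)\in\mathcal K.$$
It satisfies $|H\zeta'|\le\varepsilon$ on $Q$, and $\zeta'(y)=0$. It is therefore a source-free state for $V^y$ as well as for $V$.

By (12), $|\Theta(\zeta')|\ge\gamma^{20}$. Hence $|\zeta'|\ge\gamma^{21}$ at $x$ or at $x'$. So $V^y\in A'$, contradicting (11). ∎

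## 6. Proofs of the theorems

### Proof of Theorem 2

We may assume that $k$ is large and that $L$ is a power of 2 with $k\le L\le e^{(\log k)^2}$. Indeed, enlarging $L$ by a factor of at most $2k$ only affects the constants, and for larger $L$ the bound is trivial. Put
$$\ell=\lfloor k^{1/4}\rfloor,\quad \kappa=\ell^2,\quad \gamma=e^{-\kappa/200},\quad a=\lfloor\ell^{1/(32d)}\rfloor,\quad J=\lfloor\tfrac14\log_2k\rfloor.$$

The form $[\cdot,\cdot]_{Q_{4L}}$ vanishes on functions supported in $\Lambda_L$. Those bounded by 1 therefore form an $e^{-k}$-boundary condition on $Q_{4L}$. A quasimode as in the theorem, normalized by $\|\psi\|_\infty=1$, is a source-free state.

Let $M$ be its local amplitude for $\varepsilon=e^{-k}$, and put $D=-\log M\in[0,k/3]$. By Proposition 6, outside probability $CL^d\exp(-a^{1/3})$, every such quasimode satisfies
$$|D(z)-D(z')|\le a^{d+2}\qquad\text{for all neighbours }z,z'\in Q_{7L/2}.\tag{13}$$
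We assume (13) from now on.

**Step 1: finding separated scales.** Take $z_0$ with $|\psi(z_0)|=1$. Then $D(z_0)=0$ and $D(z_0+2Le_1)=k/3$.

We repeatedly bisect the segment between these points. We maintain endpoints $z^-,z^+$ and a window $[s_-,s_+]$ such that $D(z^-)\le s_-$ and $D(z^+)\ge s_+$. The initial window is $[0,k/3]$. At the midpoint $z$ we proceed as follows.

* If $D(z)\le s_-$, replace $z^-$ by $z$.
* If $D(z)\ge s_+$, replace $z^+$ by $z$.
* Otherwise, *record* $z$. If $D(z)$ lies in the upper half of the window, set $z^+=z$ and $s_+=D(z)-2\kappa$. If not, set $z^-=z$ and $s_-=D(z)+2\kappa$.

After $j\le J$ records, the window has width at least $2^{-j}k/3-4\kappa>a^{d+2}$. By (13), the endpoints are then not adjacent. So the procedure produces $J$ records. Label them so that
$$D(z_{j+1})\ge D(z_j)+2\kappa,\qquad D(z_J)<k/3.$$

All midpoints visited are determined by $z_0$ and by one unit interval in the final segment. Hence $(z_1,\dots,z_J)$ belongs to a non-random family of at most
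$$2L^{d+1}(\log_22L)^J\tag{14}$$
tuples.

Put $P_j=z_j+Q_\ell$ and $h_j=\max_{P_j^+}|\psi|$. By (13), $D$ varies by at most $C\ell a^{d+2}\le\kappa/200$ on $P_j^+$. So the sets $P_j^+$ are disjoint, and
$$e^{-k/3}<M(z_j)\le h_j\le M(z_j)/\gamma,\qquad h_i\le e^{-\kappa}h_j\quad(i>j).\tag{15}$$

**Step 2: multiplying the gains.** Fix any tuple for which the sets $P_j^+$ are disjoint, and put $W_j=\bigcup_{i>j}P_i$. Let $\mathcal K_j$ consist of the restrictions to $P_j^+$ of all functions $f$ supported in $\Lambda_L$ such that:

* $\|f\|_\infty\le e^{k/3}$;
* $|f|\le1$ on $P_j^+$, and $|f|\le e^{-\kappa}$ on $W_j^+$;
* $|Hf|\le e^{-2k/3}$ outside $P_j\cup W_j$.

This set is convex and symmetric, and it depends only on $V$ outside $P_j\cup W_j$.

For two such functions $f,g$, the sum of $f\Delta g-g\Delta f=fHg-gHf$ over $\mathbb Z^d$ is zero. Estimating the terms outside $P_j$ gives
$$|[f,g]_{P_j}|\le L^d\big(4de^{-2\kappa}+2e^{-k/3}\big)\le e^{-\kappa}.$$
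So, conditionally on $V$ outside $P_j\cup W_j$, the set $\mathcal K_j$ is an $e^{-\ell^2}$-boundary condition on $P_j$.

Let $\mathcal E_j$ be the event that $\mathcal K_j$ contains a source-free state of size at least $\gamma$, with size measured around $z_j$. By Proposition 9, its conditional probability is at most $q=Ck^{-1/384}$.

The event $\mathcal E_j$ depends only on $V$ outside $W_j$. Thus $\mathcal E_1,\dots,\mathcal E_{j-1}$ are all determined by $V$ outside $P_j\cup W_j$. Successive conditioning gives
$$\mathbb P(\mathcal E_1\cap\dots\cap\mathcal E_J)\le q^J.$$

If a quasimode $\psi$ produces this tuple, then (15) shows that $\psi/h_j$ witnesses $\mathcal E_j$ for every $j$. By (14), the probability that a quasimode exists is therefore at most
$$CL^d\exp(-a^{1/3})+2L^{d+1}\big(C(\log k)^2k^{-1/384}\big)^J\le CL^{d+1}e^{-c(\log k)^2}.\qquad∎$$

### Proof of Theorem 1

We return to the original i.i.d. potential and may assume that $\varepsilon$ is small. Let $I=(E-2\varepsilon,E+2\varepsilon)$, and let $H_L$ be the restriction of $H$ to $\Lambda_L$.

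The expected normalized eigenvalue counting measures of $H_{nL}$ converge weakly to $\mathcal N$ as $n\to\infty$. Decoupling $\Lambda_{nL}$ into $n^d$ translates of $\Lambda_L$ is a perturbation of rank at most $2dn^dL^{d-1}$. Hence
$$\mathcal N(I)\le L^{-d}\,\mathbb E\operatorname{Tr}\mathbf 1_I(H_L)+4d/L.$$

Suppose that $\operatorname{Tr}\mathbf 1_I(H_L)>2dL^{d-1}$. Then the corresponding spectral subspace contains a real $\psi\ne0$ that vanishes on the inner boundary of $\Lambda_L$. Its extension by zero satisfies
$$\|(H-E)\psi\|_\infty\le2\varepsilon\|\psi\|_2\le2\varepsilon L^{d/2}\|\psi\|_\infty.$$

Take $k=\frac12\log(1/\varepsilon)$ and $L=\lceil\exp(c(\log k)^2/(d+2))\rceil$, where $c$ is the constant of Theorem 2. Then $2\varepsilon L^{d/2}\le e^{-k}$, and Theorem 2 gives
$$\mathcal N(I)\le\frac{6d}{L}+CL^{d+1}e^{-c(\log k)^2}\le C'\exp\big(-c'(\log\log1/\varepsilon)^2\big).\qquad∎$$
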